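\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref,algorithm}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\exb}{\overline{\mathrm{ex}}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Exact Maximum-Weight Matching in General Graphs in $\Ot(\sqrt n)$ Semi-Streaming Passes}
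\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds an exact maximum-weight matching in a general $n$-vertex graph using $\Ot(\sqrt n)$ passes over the edges and $\Ot(n)$ bits of memory. To our knowledge, no published semi-streaming algorithm for general graphs uses $n^{1-\Omega(1)}$ passes, even without weights, and the best published bound for unweighted bipartite graphs is $n^{2/3+o(1)}$. The proof has two parts. The first is an $\Ot(\sqrt N)$-pass solver for constraint systems whose metric entropy at resolution $\gamma$ is at most $N/\gamma$. The second is a structure theorem for nearly tight odd cuts, which brings Edmonds' dual into this form. Our bounds concern passes and memory only; the algorithm does not run in polynomial time.
\end{abstract}

\section{Introduction}

Maximum matching has been a central problem of the semi-streaming model since the model was introduced~\cite{FKM05}. An algorithm reads the edges of an $n$-vertex graph in several passes and has memory nearly linear in $n$. By Edmonds' theorem~\cite{Edm65}, the weighted problem is the linear program
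\[
\max_{x\ge 0}\ \sum_e w_ex_e\quad\text{s.t.}\quad x(\delta(v))\le 1\ \ (v\in V),\qquad x(E[S])\le \tfrac{|S|-1}{2}\ \ (|S|\text{ odd}).
\]
In bipartite graphs the odd-set constraints are redundant, and the dual has $n$ variables. In general graphs it has exponentially many.

Approximate matchings can be found in few passes. In general weighted graphs, a $(1-\eps)$-approximation takes $O(\eps^{-1}\log n)$ passes~\cite{AG18,Ass24}. Recent algorithms take $O(\eps^{-2})$ passes in the unweighted case~\cite{Ter26,Che26}. An exact answer needs $\eps<1/n$, and then these bounds exceed $n$.

Progress on exact algorithms has been confined to bipartite graphs and flows. For $m$ edges, Liu et al.~\cite{LSZ23} solve weighted bipartite matching in $\Ot(\sqrt m)$ passes. For unweighted bipartite graphs, Assadi et al.~\cite{AJJ22} obtained $n^{3/4+o(1)}$ passes, and Hoppenworth et al.~\cite{HLMT26} improved this to $n^{2/3+o(1)}$. Van den Brand, Song and Weng~\cite{BSW26} reach $\Ot(\sqrt n)$ passes for minimum-cost flow, with $\Ot(n^{3/2})$ memory. At least $\Omega(\log n/\log\log n)$ passes are necessary~\cite{GO16}. We know of no published semi-streaming algorithm that solves general matching exactly in $n^{1-\Omega(1)}$ passes.

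In this paper we show that $\Ot(\sqrt n)$ passes and $\Ot(n)$ memory suffice for general weighted graphs. The pass count equals the iteration count that the Lee--Sidford method~\cite{LS14} attains for bipartite matching, although we use no barrier function.

\para{Pricing odd sets.}
The size of the dual is also the obstacle in other models. Cutting planes give nearly linear communication for bipartite matching~\cite{BBE22}, while the protocol of Cheng et al.~\cite{CJSY26} for general graphs uses $\Ot(n^{3/2})$ bits. The work closest to ours in technique is the quantum query algorithm of Lu, Ren, Liu and Tang~\cite{LRLT26}, and we take two ideas from it. First, each edge has its own error scale, which is halved unless some nearly optimal dual gives the edge a surplus. Second, progress is measured by a regularizer that gives more weight to shorter and coarser descriptions of a dual. Their descriptions fail on some pairs, and they pay for these pairs with more expensive queries. A streaming algorithm has no such option. We avoid exceptional pairs by proving a structure theorem for odd cuts.

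\section{Our Results}

The input is a simple graph with weights in $\{1,\dots,W\}$, presented as a stream of edges in arbitrary order. We write $\Lambda=\log_2(nW)$, and $\Ot$ hides powers of $\Lambda$. Memory means the state retained from one edge to the next. The update of this state may be an arbitrary function of the state, the edge and fresh random bits. Neither the time nor the scratch space of an update is charged. This is the model to which communication-based lower bounds such as~\cite{GO16} apply.

\begin{theorem}[Matching Algorithmic Result]\label{thm:main}
There is a randomized algorithm that makes $\Ot(\sqrt n)$ passes, uses $\Ot(n)$ bits of memory, and with high probability outputs a maximum-weight matching of a general graph.
\end{theorem}

\para{Compressible systems.}
The square root comes from a general solver. It is given a set of candidates, for us dual solutions, and each constraint in the stream has a slack at each candidate.

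\begin{theorem}[Informal Solver Result]
Suppose that for every $\gamma$, some $N/\gamma$ bits about a candidate determine all its slacks to within $\gamma$. In $\Ot(\sqrt N)$ passes with $\Ot(N)$ memory, we can either refute every candidate or find a distribution on candidates with small expected violation on each constraint.
\end{theorem}

Storing a constraint with large expected violation lowers a potential whose range is $\Ot(N)$. If a pass lowers it by less than $\sqrt N$, no constraint ends the pass with expected violation above $\Ot(\sqrt N)$. Averaging $\Ot(\sqrt N)$ such distributions removes this error. Appendix~\ref{app:core} gives the proof. Appendix~\ref{app:scale} extends the solver to systems that become compressible only after each constraint is suitably rescaled.

\para{Threading odd cuts.}
The prices that odd sets put on edges are not directly compressible. A price can behave like $\max\{p_u-p_v,0\}$, where $p$ is a potential on the vertices. The edge then has no slack in any feasible dual, and nothing reveals how close $p_u$ is to $p_v$. We expose $p$ by grouping cuts into families within which they can be added up as a potential. The difficulty is to do so with only $\Ot(n)$ coordinates in total.

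\begin{theorem}[Informal Structure Result]
Given a distribution on perfect matchings, we can group odd cuts into such families and list $\Ot(1)$ families at each sampled edge. For every odd cut, the weight of its edges that do not list its family is at most $\Ot(1)$ times its excess, that is, the amount by which its odd-set constraint fails to be tight.
\end{theorem}

Section~\ref{sec:thread} proves this. By complementary slackness, a nearly optimal dual has small total excess, so the part of its prices that the potentials miss has a short description.

\section{Main Algorithm}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}, given a pricing procedure that is constructed in the appendices. Add isolated vertices so that $n\ge8$ is a power of two, and assume that the stream is nonempty. Give each stream edge the cost $c_e=W-w_e$. Between every two vertices add a \emph{virtual} edge of cost $W$. It suffices to find a perfect matching of minimum cost $\OPT$. The algorithm keeps a set $H$ of stream edges, which implicitly includes all virtual edges. Let $\OPT_H$ be the optimum within $H$.

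\subsection{Duals}
An \emph{odd cut} is a partition of $V$ into two odd sets, denoted by either shore $S$. Let $\delta(S)$ be the set of pairs it separates. For a perfect matching $M$, the \emph{excess} $\ex(S,M)=|M\cap\delta(S)|-1$ is even and nonnegative. A \emph{dual} $D=(z,y)$ has a real $z_v$ for each vertex and $y_S\ge0$ for each odd cut. Its prices, slacks and value are
\[
\pi_D(uv)=z_u+z_v+\sum_{S:\,uv\in\delta(S)}y_S,\qquad s_e(D)=c_e-\pi_D(e),\qquad \val(D)=\sum_vz_v+\sum_Sy_S.
\]
It is \emph{feasible} for a set of edges if their slacks are nonnegative. For every perfect matching $M$,
\begin{equation}\label{eq:cs}
c(M)-\val(D)=\sum_{e\in M}s_e(D)+\sum_Sy_S\,\ex(S,M).
\end{equation}

\begin{fact}[\cite{Edm65,CM78}]\label{fact:ed}
The convex hull of the perfect matchings of a graph is given by $x\ge0$, $x(\delta(v))=1$, and $x(\delta(S))\ge1$ for odd $S$. For any costs, if a perfect matching exists, the minimum cost equals the maximum value of a feasible dual. The maximum is attained by a dual supported on a laminar family of sets with $3\le|S|\le n-3$.
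\end{fact}

Call a dual \emph{rounded} if its support has this form and its entries are multiples of $1/(100n)$ of magnitude at most $4n^2W$. There are $e^{O(n\Lambda)}$ rounded duals.

\begin{lemma}\label{lem:round}
If $D$ is feasible for the virtual edges and $\val(D)\ge-nW$, then some rounded dual has prices at most those of $D$ and value at least $\val(D)-1/50$.
\end{lemma}
\begin{proof}
Apply Fact~\ref{fact:ed} to the costs $\pi_D$. This gives a laminar dual with no larger prices and no smaller value. Every pair lies in a virtual perfect matching, and every set in the support has positive excess for one. So \eqref{eq:cs} gives $|\pi(uv)|\le2nW$ and $y_S\le nW$. There are at most $n$ sets, hence $|z_u+z_v|\le2n^2W$ for all pairs, and $|z_v|\le3n^2W$. Round all entries down.
\end{proof}

\subsection{Scales and the pricing procedure}
A \emph{cluster graph} is a simple graph on $V$ whose nontrivial components, its \emph{clusters}, have conductance $\Omega(1/\log n)$. The edges of any simple graph can be partitioned into $O(\log n)$ cluster graphs. This follows by repeating the standard expander decomposition, which keeps half the edges inside clusters~\cite{KVV04}.

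Each cluster graph $G$ that we use has a \emph{scale} $a$. Every possible edge, meaning a pair together with a cost, is \emph{assigned} to some $(G,a)$ that has both its ends in one cluster. We write $a_e=a$. Fix $h=Cn\Lambda^3$ for a large constant $C$.

\begin{definition}
Given $H$, $M$ and $\Delta$, the pair $(G,a)$ is \emph{supported} if some distribution on perfect matchings in $H$ has expected cost at most $c(M)+2\Delta$ and matches each pair of $G$ with probability at least $\Delta/(128ha)$.
\end{definition}

\begin{theorem}\label{thm:price}
Suppose the memory holds $H$, a perfect matching $M\subseteq H$, a number $\Delta\in[1,nW]$, edges $e_1,\dots,e_h\in H$, and an assignment to $\Ot(1)$ supported cluster graphs with scales in $[\Delta/n,W]$. Let $1/\eta=\Ot(1)$. The procedure \textsc{Price} uses $\Ot(\sqrt n)$ passes and $\Ot(n)$ further bits, and enlarges $H$ to $H'$. With high probability, either $\OPT_{H'}\le c(M)-\Delta/8$, or it returns a rounded dual $D$ and a set $I\subseteq[h]$ such that:
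\begin{enumerate}
\item $D$ is feasible for $H$, $\val(D)\ge c(M)-5\Delta/16$, and $s_e(D)\ge-\eta a_e$ for all stream edges $e$;
\item $s_{e_i}(D)\ge a_{e_i}/4$ for all $i\notin I$;
\item every dual $D'$ feasible for $H'$ with $\val(D')\ge c(M)-3\Delta/16$ has $\sum_{i\in I}s_{e_i}(D')/a_{e_i}\le4h$.
\end{enumerate}
\end{theorem}

We prove this in Appendix~\ref{app:price}. To pass from a sample to the whole stream we use Occam's razor~\cite{BEHW87}. The form below follows from Hoeffding's inequality and a union bound.

\begin{fact}\label{fact:occam}
Fix at most $e^{h/16}$ predicates on a finite set $U$, and draw $h$ independent uniform elements. With probability $1-e^{-h/16}$, each predicate that holds on at least half of the sample holds on at least a quarter of $U$.
\end{fact}

\begin{algorithm}[h]
\caption{Minimum-cost perfect matching}\label{alg:main}
\begin{algorithmic}[1]
\State $H\gets$ the virtual edges; $M\gets$ any perfect matching in $H$; $\Delta\gets nW$
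\State Assign every edge to the hypercube on $V$, with scale $W$
\While{$\Delta\ge1$}\Comment{a phase}
\State Mark every edge \emph{pending}
\While{some stream edge is pending}\Comment{a round}
\State Sample $h$ pending stream edges $e_1,\dots,e_h$ uniformly and add them to $H$
\State Run \textsc{Price}, enlarging $H$
\If{$\OPT_H\le c(M)-\Delta/8$} replace $M$ by an optimum in $H$ and restart the phase
\EndIf
\State For each scale $a$, split $\{e_i: i\in I,\ a_{e_i}=a\}$ into cluster graphs of scale $a/2$
\State Mark \emph{settled} each pending $e$ with $s_e(D)\ge a_e/4$
\State Mark \emph{refined} each pending $e$ with both ends in a new cluster of scale $a_e/2$
\EndWhile
\State Reassign each refined edge to its new cluster graph; $\Delta\gets\Delta/2$
\EndWhile
\State \Return $M$
\end{algorithmic}
\end{algorithm}

In Algorithm~\ref{alg:main}, marks and assignments are not stored edge by edge. They are recomputed from the duals and cluster graphs of earlier rounds. A restart discards the marks and cluster graphs of the current phase. Here and in the subroutines, we abort if a resource bound is exceeded or a promised object does not exist.

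\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Rounds.} Every sampled edge is settled or refined. The predicate ``settled or refined'' is described by a rounded dual and $O(\Lambda\log n)$ partitions of $V$, which take $O(n\Lambda^3)$ bits. By Fact~\ref{fact:occam}, each round removes a quarter of the pending stream edges. So a phase without restarts has at most $R=O(\log n)$ rounds, and we use $O(\Lambda^4)$ cluster graphs in all.

Fix an optimal matching $M^*$, and let $A$ be the sum of $a_e$ over its stream edges. We show that throughout phase $t=0,1,\dots$, where $\Delta=nW/2^t$, all cluster graphs in use are supported and
\begin{equation}\label{eq:inv}
c(M)\le\OPT+\Delta,\qquad A\le(1+2Rt)\Delta.
\end{equation}
Both inequalities hold for $t=0$. Scales at most halve in each phase, so they lie in $[\Delta/n,W]$. Put $\eta=1/(8+16R\Lambda)$, so that $\eta A\le\Delta/8$.

\emph{Support.} Consider a round without a restart, so that $\OPT_H>c(M)-\Delta/8$. Let $D'$ be feasible for $H$ with value $\OPT_H-\tau$. Mix it with an optimal dual for $H$, giving $D'$ the weight $(1+16\tau/\Delta)^{-1}$. The mixture has value at least $\OPT_H-\Delta/16$, so Theorem~\ref{thm:price}(3) gives
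\[
\sum_{i\in I}s_{e_i}(D')/a_{e_i}\le4h(1+16\tau/\Delta).
\]
Put $\theta_e=\Delta/(64ha_e)$ for $e\in\{e_i:i\in I\}$, and $\theta_e=0$ otherwise. Then
\[
\val(D')+\sum_e\theta_es_e(D')\le\OPT_H+\Delta/16.
\]
The left side is the dual objective for minimizing cost over the perfect matching polytope of $H$ subject to $x\ge\theta$. So this program has a solution of cost at most $\OPT_H+\Delta/16\le\OPT+2\Delta$. In a later phase with parameter $\Delta'$, mix that solution, with weight $\Delta'/\Delta$, with the then current $M$. This shows that the new cluster graphs are supported in all later phases. The same mixing applies to the hypercube, starting from the uniform distribution on its $\log_2n$ coordinate matchings.

\emph{Progress.} Apply \eqref{eq:cs} to $M^*$ and the dual $D$ of a round. Writing $s^+=\max\{s,0\}$, we get
\[
c(M)-\OPT+\sum_{e\in M^*}s_e(D)^+\le 5\Delta/16+\eta A<\Delta/2.
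\]
This gives the first part of \eqref{eq:inv} for the next phase. It also shows that the edges of $M^*$ settled in the round have total scale at most $2\Delta$. All unsettled stream edges have their scales halved, so the new value of $A$ is at most $A/2+R\Delta$. This gives the second part.

By \eqref{eq:inv}, a phase restarts at most eight times. Hence there are $\Ot(1)$ calls to \textsc{Price}, and we can keep everything they store. At the end $c(M)<\OPT+1$, so $M$ is optimal.
\end{proof}

\section{Construction of Threaded Families of Odd Cuts}\label{sec:thread}

Fix a perfect matching $M$. In this section, matchings are sets of pairs and costs play no role. If exactly one edge of $M$ leaves $S$, we call its end in $S$ the \emph{base} of $S$.

\begin{definition}
A family of sets, each left by exactly one edge of $M$, is \emph{threaded} if there is a sequence of distinct vertices with the following property. Each member meets the sequence in an initial segment that ends at its base, and the next vertex is the $M$-partner of that base.
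\end{definition}

\begin{theorem}\label{thm:thread}
Let $M_1,\dots,M_T$ be independent samples from a distribution on perfect matchings, where $T\le(nW)^{O(1)}$. Put
\[
\exb(S)=\ex(S,M)+\sum_{t\le T}\ex(S,M_t)/t.
\]
With probability at least $0.9$, there are $\Ot(n)$ threaded families, called \emph{classes}, and a set $\cC(t,f)$ of $\Ot(1)$ classes for each $t\le T$ and $f\in M_t$, such that:
\begin{enumerate}
\item Each odd cut $S$ appears at most once, through one of its shores. We write $\cl(S)$ for its class, and $\cl(S)=\bot$ if it has none.
\item For every odd cut $S$ and every $T'\le T$, the number of pairs $(t,f)$ with $t\le T'$, $f\in M_t\cap\delta(S)$ and $\cl(S)\notin\cC(t,f)$ is $\Ot(T'\,\exb(S))$.
\end{enumerate}
\end{theorem}

We first record why threaded families are useful.

\begin{lemma}\label{lem:level}
Let $\cA$ be threaded. Any two members have odd intersection, and one contains the base of the other. If $\phi=\sum_{S\in\cA}y_S\one_S$ with $y\ge0$, then the set $\{\phi>t\}$ is odd for all $0\le t<\sum_Sy_S$.
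\end{lemma}
\begin{proof}
Of two members, take one with the shorter initial segment. Its base lies in both, and the $M$-edge at this base is the only one that leaves the intersection. This proves the first claim. Along the sequence, $\phi$ decreases from $\sum_Sy_S$ to $0$, and it drops only across edges of $M$. On all other edges of $M$ it is constant. So exactly one edge of $M$ leaves $\{\phi>t\}$.
\end{proof}

We next treat cuts without excess. These are the tight cuts of matching theory~\cite{ELP82}. The goal resembles the connectivity carcass for minimum Steiner cuts~\cite{DV94}, but the proofs below are direct.

Let $X$ be a connected component of the union of $M_0=M,M_1,\dots,M_k$, and fix a root $r\in X$. Call $S\subseteq X\setminus\{r\}$ \emph{tight} if each of these matchings leaves it exactly once. By submodularity of cuts, two tight sets with odd intersection have tight intersection and tight union.

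By a \emph{cycle} we mean a component of the multigraph $M\cup M_t$, where a doubled edge counts as a cycle of length two. A cut crosses a cycle an even number of times. So a tight set crosses it either not at all or exactly twice, once at its $M$-edge.

\begin{lemma}\label{lem:four}
For each $v\in X\setminus\{r\}$, the tight sets containing $v$ can be split into four threaded families. In particular, $v$ lies in at most four maximal tight sets avoiding any given vertex set.
\end{lemma}
\begin{proof}
Take a shortest sequence of cycles $Z_1,\dots,Z_q$ with $v\in Z_1$ and $r\in Z_q$, in which $Z_i$ and $Z_{i+1}$ share a vertex $x_i$. Put $x_0=v$ and $x_q=r$. By minimality, nonconsecutive cycles are disjoint and $x_{i-1}\ne x_i$. Thus $Z_i$ consists of two paths $P_i^1,P_i^2$ from $x_{i-1}$ to $x_i$.

Let $S\ni v$ be tight. Every cycle that $S$ crosses contains its base, so $S$ crosses at most two of the $Z_i$. Membership in $S$ changes an odd number of times along $x_0,\dots,x_q$. It therefore changes exactly once, say from $x_{i-1}$ to $x_i$. Each of $P_i^1,P_i^2$ is then crossed once, and one of them, $P_i^b$, is crossed at the $M$-edge. Also $Z_j\subseteq S$ for $j\le i-2$, and $Z_j\cap S=\emptyset$ for $j\ge i+2$. Put $S$ into the family $(i\bmod2,\,b)$. The concatenation of the paths $P_j^b$ with $j\equiv i\pmod 2$ threads this family.

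For the last claim, two sets in the same family have a tight union, so they cannot be distinct and both maximal.
\end{proof}

\begin{lemma}\label{lem:hit}
Every $K\subseteq X\setminus\{r\}$ has a subset $P(K)$ of size at most $p=O(\log n)$ that meets all tight $S\subseteq K$ with $|S|>\frac{19}{20}|K|$.
\end{lemma}
\begin{proof}
Call these sets \emph{large}. For bases $a,a'$ of large sets, write $a\to a'$ if every large set with base $a$ contains $a'$. We claim that among any five bases $a_1,\dots,a_5$ there is an arrow between two distinct ones. Otherwise, for $i\ne j$, choose a large $S_{ij}$ with base $a_i$ that misses $a_j$. These twenty sets have a common vertex. Tight sets with the same base have odd intersection, so $S_i=\bigcap_{j\ne i}S_{ij}$ is tight with base $a_i$. By Lemma~\ref{lem:four}, two of the $S_i$ lie in one threaded family. Then one contains the base of the other, a contradiction.

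By Tur\'an's theorem, any set $Q$ of bases has a member that receives arrows from at least $|Q|/8$ members, counting itself. Put it in $P(K)$, delete those members, and repeat.
\end{proof}

Define the \emph{region} of a family to be the union of its members.

\begin{lemma}\label{lem:region}
The tight sets can be split into at most $4|X|$ threaded families so that each vertex lies in the regions of $O(\log^3n)$ families.
\end{lemma}
\begin{proof}
We grow a set of \emph{pivots}, initially empty. Call a tight set \emph{free} if it contains no pivot. Each vertex has a weight, initially $1$. While a free set exists, do the following.

Choose a maximal free set $K$ of largest weight. Let $F$ be the union of all maximal free sets that meet $P(K)$. For each $v\in P(K)$ in turn, split the free sets containing $v$ into four new families by Lemma~\ref{lem:four}, and make $v$ a pivot. The regions of these at most $4p$ families lie in $F$. Finally, halve the weights in $K$, and multiply those in $F\setminus K$ by $1+1/(8p)$.

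By Lemma~\ref{lem:four}, $F$ is a union of at most $4p$ maximal free sets, so it weighs at most $4p$ times as much as $K$. Hence the total weight never increases.

Fix a vertex $v$. Suppose that $K$ and later $K'$ are chosen, and that both lie in the same family of Lemma~\ref{lem:four} for $v$. Then $K\cup K'$ was free when $K$ was chosen, so $K'\subseteq K$. Since $K'$ avoids $P(K)$, we have $|K'|\le\frac{19}{20}|K|$. Thus the weight of $v$ is halved $O(\log n)$ times. It never exceeds $n$, so $v$ lies in $F$ in only $O(p\log n)$ steps.
\end{proof}

It remains to handle cuts that are tight for only an initial run of the samples.

\begin{proof}[Proof of Theorem~\ref{thm:thread}]
Let $b=\log_2n$, and let $U_k$ be the union of $M,M_1,\dots,M_k$. We use the $\Ot(1)$ indices $k=T$ and $k=jq$, where $q$ is a power of two, $1\le j\le b$, and $(b+1)q\le T$. For each index, apply Lemma~\ref{lem:region} to every component of $U_k$. Each resulting family will give one class.

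Call a matching $M'$ \emph{$k$-bad} for $e\in M$ if the cycle of $M\cup M'$ through $e$ meets a second component of $U_k$ that is at least as large as the component of $e$. No $M_t$ with $t\le k$ is $k$-bad. Let $\beta_k(e)$ be the probability that a fresh sample is $k$-bad for $e$. By Chernoff bounds and a union bound, for a large constant $C'$ the following hold with probability $0.9$, for all $e$, $j$ and $q$.
\begin{itemize}
\item If $\beta_{jq}(e)>C'\Lambda/q$, then one of $M_{jq+1},\dots,M_{(j+1)q}$ is $jq$-bad for $e$.
\item Otherwise, for every $T'\le T$, at most $6C'\Lambda T'/q$ of $M_1,\dots,M_{T'}$ are $jq$-bad for $e$.
\end{itemize}
In the first case, the component of $e$ at least doubles from $U_{jq}$ to $U_{(j+1)q}$. This cannot happen $b$ times. So for each $e$ and $q$, some $j=j(e,q)$ falls in the second case.

\emph{Classes.} If $\exb(S)\ge1/(b+1)$, let $\cl(S)=\bot$. Otherwise exactly one edge $e\in M$ crosses $S$. If $\exb(S)=0$, let $k=T$. If not, let $q$ be the largest power of two with $(b+1)q<1/\exb(S)$, and let $k=j(e,q)q$. This index is valid because $\exb(S)\ge2/T$. In both cases $\ex(S,M_t)=0$ for all $t\le k$, and at most $\Ot(T'\exb(S))$ of $M_1,\dots,M_{T'}$ are $k$-bad for $e$.

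Let $X$ be the component of $U_k$ containing $e$, and take the shore $S$ that avoids its root. For $t\le k$, the crossing edge of $M_t$ lies on a cycle with $e$, so $S\cap X$ is tight. Put $S$ in the class given by the family of $S\cap X$. The sequence that threads this family lies in $X$, so it also threads the class. By the region of the class we mean the region of the family.

\emph{Lists.} Let $f\in M_t$ lie on the cycle $Z$ of $M\cup M_t$. For each index $k$, take a largest component of $U_k$ that meets $Z$. Walk along $Z$ from $f$ in both directions, and let $v,v'$ be the first vertices reached in that component; they may be the ends of $f$. Put into $\cC(t,f)$ all classes of index $k$ whose region contains $v$ or $v'$. By Lemma~\ref{lem:region}, $|\cC(t,f)|=\Ot(1)$.

\emph{Counting.} If $\cl(S)=\bot$, the total number of crossing pairs is at most $T'+T'\exb(S)=\Ot(T'\exb(S))$. Now let $S$ have a class, with $e,k,X$ as above. Matchings with positive excess contribute at most $\frac32T'\exb(S)$ pairs. The other $k$-bad matchings contribute one pair each. Any remaining $M_t$ has a single crossing edge $f$, which lies on the cycle $Z$ through $e$, and $X$ is the unique largest component meeting $Z$. The path from $v$ to $v'$ through $f$ has no interior vertex in $X$, so it does not use $e$. It is therefore crossed exactly once, and one of $v,v'$ lies in $S\cap X$. Hence $\cl(S)\in\cC(t,f)$.
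\end{proof}

\section{Extensions and Open Problems}

\subsubsection*{Related problems.}
Adding $nW$ to every weight reduces the maximum-weight perfect matching problem to Theorem~\ref{thm:main}. If the edges are split between two parties, they can simulate the algorithm by exchanging its memory. This solves weighted general matching in $\Ot(\sqrt n)$ rounds with $\Ot(n)$ bits per round.

\subsubsection*{Open questions.}\leavevmode

\para{Polynomial time.}
Our solver maximizes entropy over exponentially many duals. We do not know how to attain the same bounds with efficient updates.

\para{Fewer passes.}
Reachability needs only $n^{1/3+o(1)}$ passes~\cite{HLMT26}. We do not know whether general matching can also go below $\sqrt n$.

\para{Matroid intersection.}
The solvers in the appendices make no reference to matchings. Applying them to matroid intersection would require an analogue of Theorem~\ref{thm:thread} for flats.

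\appendix

\section{A Solver for Compressible Systems}\label{app:core}

Let $\Omega$ be a finite set of \emph{candidates}, and let $\cJ$ be a finite set of \emph{constraints} with slacks $\sigma_j:\Omega\to\mathbb R$. These objects are determined by the memory. The stream presents an unknown subset $J\subseteq\cJ$. A \emph{survivor} is a candidate with nonnegative slack on all constraints stored so far. Write $\sigma^-=\max\{-\sigma,0\}$. Whenever we choose an object without using randomness, we use a fixed rule, so it can be recomputed from the memory.

\begin{definition}
A family of functions on $\Omega$ is \emph{$N$-compressible} if, for every $\gamma>0$, there is a partition $\cP_\gamma$ of $\Omega$ into at most $e^{N/\gamma}$ cells such that each function varies by at most $\gamma$ on each cell.
\end{definition}

For $\gamma\ge2N$ there is a single cell. The property passes to subsets of $\Omega$. Multiplying the functions by constants of magnitude at most $\lambda$ multiplies $N$ by at most $\lambda$. The union of two families has parameter $N_1+N_2$, and their termwise sum has parameter $2(N_1+N_2)$.

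\begin{theorem}\label{thm:core}
Let $(\sigma_j)_{j\in\cJ}$ be $N$-compressible with $N\ge2$. Let $0<\eta<1$ and $\ell\ge\ln|\cJ|+\ln(N/\eta)$, and let $\rho_1,\dots,\rho_h\ge0$ be given functions on $\Omega$, called \emph{rewards}. There is an algorithm using $\sqrt N\,\poly(\ell/\eta)$ passes and $N\poly(\ell/\eta)$ bits that stores some constraints of $J$. With probability $1-e^{-\Omega(\sqrt N)}$, either no survivor remains, or it finds a distribution $p$ on $\Omega$ with:
\begin{enumerate}
\item $\E_p\sigma_j^-\le\eta$ for all $j\in J$;
\item $\sum_{i\in I}\rho_i(\omega)\le4h$ for every survivor $\omega$, where $I=\{i:\E_p\rho_i<1/2\}$.
\end{enumerate}
\end{theorem}

The potential below follows the idea in~\cite{LRLT26} of weighting descriptions by their resolution. The doubling of weights is Clarkson's~\cite{Cla95}, and was used for streaming matching in~\cite{Ass24}.

\begin{proof}
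After scaling the slacks up by $\poly(\ell/\eta)$, it suffices to achieve $\E_p\sigma_j^-=O(\log N)$. Let $\gamma$ range over $1,2,4,\dots$, up to the first power of two that is at least $2N$. There are $L=O(\log N)$ such levels. Let $p^\gamma$ be the distribution that $p$ induces on $\cP_\gamma$, and define
\[
\Phi(p)=\sum_\gamma\gamma\,\mathrm{Ent}(p^\gamma)+\frac{NL}{h}\sum_{i}\min\{\E_p\rho_i,1\}\ \in[0,2NL].
\]
The \emph{current distribution} is a maximizer of $\Phi$ among distributions on survivors. It depends only on the set of survivors.

\emph{Two properties of the maximizer.} Let $p$ be current, let $p'$ be supported on survivors, and put $p_\eps=(1-\eps)p+\eps p'$. Entropy satisfies
\[
\mathrm{Ent}(p_\eps)\ge(1-\eps)\mathrm{Ent}(p)+\eps\,\mathrm{Ent}(p')+\eps\,\KL(p'\|p_\eps),
\]
and the reward term is concave. Using $\Phi(p_\eps)\le\Phi(p)$, dividing by $\eps$ and letting $\eps\to0$, we obtain
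\begin{equation}\label{eq:kl}
\Phi(p)-\Phi(p')\ge\sum_\gamma\gamma\,\KL(p'^\gamma\|p^\gamma).
\end{equation}
Now take $p'$ to be a single survivor $\omega$, and let $\eps$ be small. The entropy term falls by at most $\eps NL$. The $i$th minimum changes by at least $\eps(\rho_i(\omega)-1)$ if $\E_p\rho_i<1$, and by at least $-\eps$ otherwise. Maximality of $p$ then gives
\begin{equation}\label{eq:rew}
\sum_{i:\,\E_p\rho_i<1}\rho_i(\omega)\le2h.
\end{equation}

\emph{Heavy constraints.} Let $B_{j,\gamma}$ be the union of the cells of $\cP_\gamma$ on which $\sigma_j$ is everywhere negative. It contains every $\omega$ with $\sigma_j(\omega)<-\gamma$. Call $j$ \emph{heavy} for $p$ if $\gamma\,p(B_{j,\gamma})\ge1$ for some level. Storing $j$ removes all of $B_{j,\gamma}$. So by \eqref{eq:kl}, storing a constraint that is heavy for the current distribution either leaves no survivor or lowers $\max\Phi$ by at least $1$. We store only such constraints, hence at most $2NL+1$ of them.

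At the top level, $B_{j,\gamma}$ is either empty or all of $\Omega$. In the second case $j$ is heavy, and storing it leaves no survivor. In the first case,
\begin{equation}\label{eq:tail}
\E_p\sigma_j^-\le1+2\sum_\gamma\gamma\,p(B_{j,\gamma}).
\end{equation}

\emph{The algorithm.} Let $m=|\cJ|$, $K=\lceil\sqrt N\rceil$ and $T=K\lceil\log_2(3m)\rceil$. Work in rounds, some of which are \emph{accepted}. The weight of $j\in J$ is $2^u$, where $u$ counts the earlier accepted rounds whose final distribution made $j$ heavy. A round has three steps.
\begin{enumerate}
\item[(a)] In one pass, draw $\Theta(TK\ell)$ independent samples from $J$ by weight, and hold them temporarily.
\item[(b)] In a second pass, store each constraint that is heavy for the current distribution when it arrives.
\item[(c)] While a sampled constraint is heavy for the current distribution, store it. Then discard the sample.
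\end{enumerate}
Accept the round if $\max\Phi$ fell by at most $K$ during it. At most $2NL/K$ rounds are rejected. Stop after $T$ accepted rounds, with final distributions $p_1,\dots,p_T$, and output their average. The ordered list of stored constraints and the positions where accepted rounds ended determine all weights and distributions. This gives the pass and memory bounds.

\emph{Every accepted round is crudely accurate.} Fix $j\in J$ and an accepted round $t$. If $j$ was stored, then $\E_{p_t}\sigma_j^-=0$. Otherwise it was not heavy for the distribution $p$ that was current on its arrival. For any event $B$ of $\cP_\gamma$, the variational formula for relative entropy gives $p_t(B)\le\KL(p_t^\gamma\|p^\gamma)+(e-1)p(B)$. So \eqref{eq:kl} gives $\gamma\,p_t(B_{j,\gamma})\le K+2$, and \eqref{eq:tail} gives $\E_{p_t}\sigma_j^-=O(KL)$.

\emph{Most accepted rounds are accurate.} An accepted round stores at most $K$ constraints, so before the sample is drawn there are at most $(m+1)^K$ possibilities for $p_t$. No sampled constraint is heavy for $p_t$. By a union bound, the heavy constraints carry at most a $1/T$ fraction of the weight, except with probability $e^{-K\ell}$. The total weight therefore stays below $m(1+1/T)^T\le3m$. Hence each $j$ is heavy for at most $\log_2(3m)$ of the $p_t$. For the others, \eqref{eq:tail} gives $\E_{p_t}\sigma_j^-=O(L)$. The average is $O(L)+O(KL\log(3m)/T)=O(L)$, which proves (1).

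Finally, each $i\in I$ has $\E_{p_t}\rho_i<1$ for more than half of the $t$. Averaging \eqref{eq:rew} proves (2).
\end{proof}

\section{Rescaling Systems with a Linear Part}\label{app:scale}

\begin{definition}\label{def:sys}
An \emph{$(N,\ell)$-system} has at most $N$ \emph{nodes}. Each constraint $j\in\cJ$ has two end nodes and the slack
\[
s_j(\omega)=c_j-\langle A_j,\xi(\omega)\rangle+d_j(\omega).
\]
We require the following.
\begin{enumerate}
\item[(S1)] $\|\xi(\omega)\|_1\le N$. The dimension of $\xi$, and also $N$ and $|\cJ|$, are at most $e^\ell$.
\item[(S2)] Each node \emph{owns} at most $\ell$ coordinates. We can write $A_j=A_j'+A_j''$, where $A_j'$ is supported on coordinates owned by the ends of $j$, $\|A_j'\|_2\le e^\ell$, and $\|A_j''\|_2^2\le\ell$.
\item[(S3)] There are \emph{loads} $\mu_v(\omega)\ge0$ with $\sum_v\mu_v(\omega)\le N$, such that $|d_j|\le\min\{\mu_u,\mu_v\}$ when $j$ has ends $u,v$.
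\item[(S4)] The family $(d_j)$ is $N$-compressible.
\end{enumerate}
\end{definition}

Because $A'_j$ may be huge, the slacks need not be compressible with a parameter near $N$. We can still solve the system if violations are allowed to cancel against surpluses.

\begin{theorem}\label{thm:scale}
Consider an $(N,\ell)$-system, rewards $\rho_1,\dots,\rho_h\ge0$, and $\eta\in[e^{-\ell},1)$. There is an algorithm using $\sqrt N\,\poly(\ell/\eta)$ passes and $N\poly(\ell/\eta)$ bits that stores some constraints of $J$. With probability $1-\poly(\ell)e^{-\Omega(\sqrt N)}$, either no survivor remains, or it finds a distribution $p$ on $\Omega$ and a set $I\subseteq[h]$ with:
\begin{enumerate}
\item $\E_ps_j\ge-\eta$ for all $j\in J$;
\item $\E_p\rho_i\ge1/4$ for $i\notin I$, and $\sum_{i\in I}\rho_i(\omega)\le4h$ for every survivor $\omega$.
\end{enumerate}
\end{theorem}

We may assume that $\ell$ exceeds a large constant. We need three lemmas. The first is Maurey's argument~\cite{Pis81}, and the second adapts the determinant bound for online ridge leverage scores~\cite{CMP16}.

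\begin{lemma}\label{lem:maurey}
Let $f_j(\omega)=b_j+\langle\beta_j,v(\omega)\rangle$ with $\|\beta_j\|_2\le\alpha$ and $\|v(\omega)\|_1\le Q$. If there are at most $e^{3\ell}$ functions and coordinates, then the family is $O(\alpha Q\ell^{3/2})$-compressible.
\end{lemma}
\begin{proof}
Put $g=\gamma/(4\alpha\sqrt\ell)$. Round each coordinate of $v(\omega)$ independently and without bias to an adjacent multiple of $g$. By Hoeffding's and Markov's inequalities, some outcome has $\ell_1$-norm at most $2Q$ and changes every $f_j$ by at most $\gamma/2$. There are at most $(2e^{3\ell}+1)^{\lfloor2Q/g\rfloor}$ such vectors. Group the candidates by their outcome.
\end{proof}

Let $k\ge8\ell$, and let $\kappa_j\ge1$ be given numbers. Write $\hat A_j=A_j/\kappa_j$. For a list $B$ of constraints, put $\Sigma_B=\mathrm{Id}+\frac1k\sum_{i\in B}\hat A_i\hat A_i^\top$. Say that $B$ \emph{spans} $j$ if $\hat A_j^\top\Sigma_B^{-1}\hat A_j\le8\ell$.

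\begin{lemma}\label{lem:span}
Any list $J_1$ of at most $e^{2\ell}$ constraints has a sublist $B$ of length $O(k\ell N)$ that spans all remaining entries and has the following property. On the candidates with $\sum_{i\in J_1}|s_i|/\kappa_i\le Q$, the functions $s_j/\kappa_j$, over all $j\in\cJ$ spanned by $B$, are $O(\ell^3\sqrt kN+\ell^2Q/\sqrt k)$-compressible.
\end{lemma}
\begin{proof}
Move entries of $J_1$ into $B$ as long as some remaining entry is not spanned. Fix a set $X$ of nodes, and suppose that $t$ entries of $B$ have both ends in $X$. Form a matrix $\hat A=A'+A''$ from their rows, split according to (S2). No row is spanned by the earlier ones, so $\det(\mathrm{Id}+\frac1k\hat A\hat A^\top)\ge(1+8\ell/k)^t\ge e^{4\ell t/k}$. On the other hand, $A'$ has rank at most $\ell|X|$, so this determinant is at most
\[
\det\big(\mathrm{Id}+\tfrac2kA'A'^\top\big)\det\big(\mathrm{Id}+\tfrac2kA''A''^\top\big)\le(1+2te^{2\ell})^{\ell|X|}\,e^{2\ell t/k}.
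\]
Thus $t=O(k\ell|X|)$, and in particular $|B|=O(k\ell N)$. Apply this bound to each superlevel set of the loads and integrate. By (S3), we get $\sum_{i\in B}|d_i(\omega)|=O(k\ell N)$ for all $\omega$.

Let $B$ span $j$. Put $\psi=\Sigma_B^{-1}\hat A_j$ and $\beta_i=\langle\hat A_i,\psi\rangle/\sqrt k$. Then $\|\psi\|_2^2+\|\beta\|_2^2\le8\ell$, and
\[
\langle\hat A_j,\xi\rangle=\langle\psi,\xi\rangle+\sum_{i\in B}\beta_i\,\frac{c_i+d_i-s_i}{\kappa_i\sqrt k}.
\]
Up to an additive constant, this is the inner product of $(\psi,\beta)$ with a vector that does not depend on $j$ and has $\ell_1$-norm $O(\ell\sqrt kN+Q/\sqrt k)$. Apply Lemma~\ref{lem:maurey}, and add $d_j/\kappa_j$ using (S4).
\end{proof}

\begin{lemma}\label{lem:pred}
Let $(\sigma_j)_{j\in\cJ}$ be $N'$-compressible, with $1\le N'\le e^{2\ell}$. There is a family of $e^{O(\ell^3N')}$ predicates on $\cJ$ and a number $\zeta=\Theta(1/\ell)$ with the following property. For every distribution $p$, some predicate accepts all $j$ with $\E_p\sigma_j^+\ge1/2$, and accepts only $j$ with $\E_p\sigma_j^+\ge\zeta$.
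\end{lemma}
\begin{proof}
Use $L=\Theta(\ell)$ levels $\gamma=\frac18,\frac14,\dots$, the last being at least $2N'$. Let $G_{j,\gamma}$ be the union of the cells of $\cP_\gamma$ on which $\sigma_j\ge\gamma$ everywhere. It contains every $\omega$ with $\sigma_j(\omega)\ge2\gamma$. If it is nonempty at the last level, then it equals $\Omega$. Otherwise $\E_p\sigma_j^+\le\frac14+4\sum_\gamma\gamma\,p(G_{j,\gamma})$. In either case, $\E_p\sigma_j^+\ge1/2$ implies $p(G_{j,\gamma})\ge1/(16L\gamma)$ for some $\gamma$.

A predicate is specified by a list of $\Theta(L\ell\gamma)$ cells at each level. It accepts $j$ if, at some level, at least a $1/(32L\gamma)$ fraction of the listed cells lie in $G_{j,\gamma}$. The logarithm of the number of predicates is $O(L^2\ell N')$. Draw the cells from $p$. By Chernoff bounds, with positive probability the predicate accepts whenever some $p(G_{j,\gamma})\ge1/(16L\gamma)$, and only if some $p(G_{j,\gamma})\ge1/(64L\gamma)$. Take $\zeta=1/(64L)$.
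\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scale}]
Put $h_0=C_1k\ell^2N$ and $k=C_2\ell^{14}$, where $C_1$ and then $C_2$ are large constants. We run $T=\lceil2\ell\rceil$ stages, numbered from $0$. In stage $t$, each $j\in\cJ$ has a scale $\kappa_j(t)$, starting from $\kappa_j(0)=2^T$, and we write $\sigma_j=s_j/\kappa_j(t)$. All constraints are pending at the start of a stage. While $J$ has pending constraints, we perform the following round.
\begin{enumerate}
\item[(a)] Sample and store $h_0$ uniform pending constraints of $J$. Restrict $\Omega$ to the survivors.
\item[(b)] Apply Theorem~\ref{thm:core} to $(\sigma_j)$ with an accuracy $\eta'$ chosen below, using the sampled $\sigma_j$ as rewards. Let $p$ be its output, and let $J_1$ list the samples with $\E_p\sigma_j<1/2$. Obtain $B$ from $J_1$ by Lemma~\ref{lem:span}.
\item[(c)] Mark \emph{settled} each pending $j$ with $\E_p\sigma_j^+\ge\zeta$. Mark \emph{refined} each other pending $j$ that $B$ spans.
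\end{enumerate}
At the end of the stage, halve the scales of the refined constraints. We stop if no survivor remains at any point.

We claim that each stage has at most $R=O(\ell)$ rounds, and that $(\sigma_j)_{j\in\cJ}$ is always $N'$-compressible on the survivors, where $N'=O(\ell^6\sqrt kN)$. Assume that this holds for all earlier stages. A constraint of scale $2^T$ is spanned by the empty list. Any other constraint was spanned by some earlier list $B$ when its scale was last halved. By Theorem~\ref{thm:core}(2), all survivors satisfy the hypothesis of Lemma~\ref{lem:span} for that list, with $Q=4h_0$. So each list accounts for an $O(\ell^4\sqrt kN)$-compressible family. There are $O(\ell^2)$ lists, which gives the bound on $N'$.

To bound the rounds, fix the predicates of Lemma~\ref{lem:pred} before the sample is drawn. Consider all predicates ``$\chi$ accepts $j$ or $B$ spans $j$'', where $\chi$ is one of these and $B$ is any list of length $O(k\ell N)$. The logarithm of their number is $O(\ell^9\sqrt kN)+O(k\ell^2N)\le h_0/16$. Take the one given by the actual $p$ and $B$. It accepts all samples outside $B$, hence at least half of them, and it accepts a pending constraint only if that constraint gets marked. By Fact~\ref{fact:occam}, each round removes a quarter of the pending constraints of $J$. This proves the claim.

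After the last stage, apply Theorem~\ref{thm:core} once more, with scales $\kappa_j(T)$ and the given rewards. Output its set $I$ and a mixture of all the distributions found. Each round of stage $t$ has weight $2^{t-T}/(2R)$, and the last call has the remaining weight, which is at least $1/2$. This gives (2).

For (1), fix $j\in J$ and put $u_t=2^{t-T}\kappa_j(t)$. Then $u_0=1$. In each stage, $u_t$ stays the same if $j$ is refined, and doubles if $j$ is settled. The mixture therefore has $\E s_j^-\le\eta'(T+1)u_T$. If $j$ is never settled, then $u_T=1$. Otherwise, the last stage $t$ that settles $j$ has $u_t=u_T/2$, and so $\E s_j^+\ge\zeta u_T/(4R)$. Taking $\eta'=\min\{\eta,\zeta/(4R)\}/(T+1)$ gives $\E s_j\ge-\eta$ in both cases.

There are $O(\ell^2)$ calls to Theorem~\ref{thm:core}. We keep all they store, which determines the scales, marks and distributions.
\end{proof}

\section{The Pricing Procedure}\label{app:price}

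We now prove Theorem~\ref{thm:price}. Let $(G_i,a_i)$ be the given cluster graphs. Let $\Omega$ be the set of rounded duals that are feasible for $H$ and have value at least $c(M)-\Delta/4$. If $\Omega$ is empty, then Lemma~\ref{lem:round} gives $\OPT_H\le c(M)-\Delta/8$, and we are done. Otherwise, we build an $(\Ot(n),\Ot(1))$-system on $\Omega$ without reading the stream.

\subsection{Listing classes at vertices}
Mix uniformly the distributions that support the $G_i$, and draw $M_1,M_2,\dots,M_T$ from the mixture. With probability $0.9$, for each $i$ the first $T_i=\Ot(ha_i/\Delta)$ samples cover all pairs of $G_i$. Take $T=\max_iT_i$. By \eqref{eq:cs}, every $D\in\Omega$ satisfies
\[
\sum_Sy_S\,\exb(S)\le\frac\Delta4+\sum_{t\le T}\frac{c(M_t)-c(M)+\Delta/4}{t}.
\]
The terms on the right are nonnegative and do not depend on $D$. By Markov's inequality, their sum is $\Ot(\Delta)$ with probability $0.9$. So some sequence satisfies these two conclusions and that of Theorem~\ref{thm:thread}. We fix the first such sequence and its classes. They are determined by the memory and are not stored. From now on, a cut with a class is represented by its shore in that class.

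For each pair $f$ of $G_i$, choose $t\le T_i$ with $f\in M_t$, and put $\cC_i(f)=\cC(t,f)$. The lazy random walk on a cluster is within total variation distance $1/8$ of stationarity after $\tau=O(\log^3n)$ steps~\cite{SJ89}. For a vertex $v$ in a cluster of $G_i$, let $\cC_i(v)$ consist of the classes $\cA$ such that, with probability at least $1/8$, the $\tau$-step walk from $v$ traverses some $f$ with $\cA\in\cC_i(f)$. Then $|\cC_i(v)|=\Ot(1)$.

An odd cut $S$ splits each cluster of $G_i$ into two sides, one possibly empty. Its \emph{small side} is the one of smaller volume. In a tie, take the side that avoids a fixed vertex of the cluster. Let $S^i$ be the union of these small sides. Define the \emph{load}
\[
\lambda_{i,v}(D)=\frac1{a_i}\sum_{S:\ v\in S^i,\ \cl(S)\notin\cC_i(v)}y_S.
\]

\begin{lemma}\label{lem:load}
For every $D\in\Omega$, we have $\sum_{i,v}\lambda_{i,v}(D)=\Ot(n)$.
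\end{lemma}
\begin{proof}
Fix $i$ and $S$. Call a pair $f$ of $G_i$ \emph{unlisted} if $f\in\delta(S)$ and $\cl(S)\notin\cC_i(f)$. By Theorem~\ref{thm:thread}, there are $\Ot(T_i\exb(S))$ unlisted pairs. The walk from $v\in S^i$ crosses $S$ with probability at least $3/8$. If $\cl(S)\notin\cC_i(v)$, it therefore traverses an unlisted pair with probability at least $1/4$. Since the degrees form a stationary measure, the probabilities of traversing any one pair sum to at most $\tau$ over all starting vertices. So there are $\Ot(T_i\exb(S))$ such vertices $v$. Multiplying by $y_S/a_i$ and summing over $S$ gives $\Ot(T_i\Delta/a_i)=\Ot(h)$.
\end{proof}

\subsection{The system}
The nodes are the pairs $(i,v)$ with $v$ in a cluster of $G_i$. Consider a possible edge $e=uv$ assigned to $(G_i,a_i)$, and put $\cC_e=\cC_i(u)\cup\cC_i(v)$. For each sign vector $\epsilon\in\{\pm1\}^{\cC_e}$, we create a constraint with ends $(i,u)$ and $(i,v)$. Its slack is $(c_e-\pi_{e,\epsilon}(D))/a_i$, where
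\[
\pi_{e,\epsilon}(D)=z_u+z_v+\sum_{\cA\in\cC_e}\epsilon_\cA\sum_{S\in\cA}y_S\big(\one_S(u)-\one_S(v)\big)+\sum_{S:\ \cl(S)\notin\cC_e,\ uv\in\delta(S)}y_S.
\]
Each stream edge presents all of its $e^{\Ot(1)}$ constraints. Since $\pi_{e,\epsilon}(D)\le\pi_D(e)$, a dual that is feasible for $e$ satisfies all of them.

\begin{lemma}\label{lem:system}
These constraints form an $(\Ot(n),\Ot(1))$-system.
\end{lemma}
\begin{proof}
For a node $(i,v)$ and a class $\cA$, define
\[
\psi(v)=\sum_Sy_S\one_{S^i}(v),\qquad\psi_\cA(v)=\sum_{S\in\cA}y_S\one_{S^i}(v),\qquad\phi_\cA(v)=\sum_{S\in\cA}\pm y_S\one_{S^i}(v).
\]
The sign is $+$ if the small side in the cluster of $v$ lies inside $S$, and $-$ otherwise. Also put
\[
\nu_e=\sum_{S:\ \cl(S)\notin\cC_e}y_S\one_{S^i}(u)\one_{S^i}(v).
\]
Since $u$ and $v$ lie in one cluster,
\[
\pi_{e,\epsilon}=z_u+z_v+\psi(u)+\psi(v)+\sum_{\cA\in\cC_e}\Big(\epsilon_\cA\big(\phi_\cA(u)-\phi_\cA(v)\big)-\psi_\cA(u)-\psi_\cA(v)\Big)-2\nu_e.
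\]
The node $(i,v)$ owns the coordinates $z_v$ and $\psi(v)$, together with $\phi_\cA(v)$ and $\psi_\cA(v)$ for $\cA\in\cC_i(v)$. We divide all owned coordinates by a large $\poly(nW)$, so that their total $\ell_1$-norm is at most $1$. The remaining coordinates are $\phi_\cA(v)/a_i$ and $\psi_\cA(v)/a_i$ for $\cA\notin\cC_i(v)$. Their $\ell_1$-norm is at most $2\sum\lambda_{i,v}=\Ot(n)$. Each constraint uses $\Ot(1)$ of them, with coefficients $\pm1$. This proves (S1) and (S2). The nonlinear term is $d=2\nu_e/a_i\le2\min\{\lambda_{i,u},\lambda_{i,v}\}$, which proves (S3).

For (S4), fix $g>0$ and $D\in\Omega$. The support of $D$ is laminar, and two small sides cannot cover a cluster. So the small sides in each cluster form a laminar family. Order the vertices of each cluster so that these sides are intervals.

Fix a node $(i,v)$. The cuts counted in $\lambda_{i,v}$ have nested small sides in the cluster of $v$. List them from largest side to smallest, with weights $y_S/a_i$. Each time the cumulative weight reaches another multiple of $g$, record the node and the endpoints of the current interval. Do the same for the sublist of each class, and record the class as well. If $\lambda_{i,v}\ge g$, also record the position of $v$ in the order. In total there are at most $3\sum\lambda_{i,v}/g$ records, each of $O(\Lambda)$ bits.

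These records determine $\nu_e/a_i$ to within $\Ot(g)$. If the position of $u$ is not recorded, then $\nu_e/a_i\le\lambda_{i,u}<g$. Otherwise, in each list of $v$, the cuts whose small side contains $u$ form an initial segment. Counting the recorded intervals that contain $u$ gives the weight of that segment to within $g$. Finally, $\nu_e/a_i$ is this weight for the full list, minus the weights for the classes in $\cC_i(u)\setminus\cC_i(v)$. So we take $g$ to be $\gamma$ divided by a suitable power of $\Lambda$, and group the duals by their records.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:price}]
Apply Theorem~\ref{thm:scale} with the rewards $\rho_i(D)=s_{e_i}(D)/a_{e_i}$. These are nonnegative because $e_i\in H$. Form $H'$ by adding to $H$ the edge of every stored constraint. Then every member of $\Omega$ that is feasible for $H'$ is a survivor.

If no survivor remains, apply Lemma~\ref{lem:round} to an optimal dual for $H'$. This gives $\OPT_{H'}<c(M)-\Delta/4+1/50\le c(M)-\Delta/8$.

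Otherwise we obtain $p$ and $I$. A dual $D'$ as in (3) rounds to a survivor whose slacks are no smaller, so (3) follows from Theorem~\ref{thm:scale}(2).

Let $\bar D=(\bar z,\bar y)$ be the mean of $p$. For each class $\cA$, put $\Psi_\cA=\sum_{S\in\cA}\bar y_S\one_S$. Replace the cuts of $\cA$ by the level sets $\{\Psi_\cA>t\}$ for $0\le t<\sum_{S\in\cA}\bar y_S$, weighted by Lebesgue measure in $t$. By Lemma~\ref{lem:level}, these sets are odd, so we obtain a dual $\hat D$ of the same value. The class $\cA$ now contributes $|\Psi_\cA(u)-\Psi_\cA(v)|$ to the price of $uv$, which is at most what it contributed before. For a stream edge $e=uv$, choose $\epsilon_\cA$ to be the sign of $\Psi_\cA(u)-\Psi_\cA(v)$. Then
\[
\pi_{\hat D}(e)\le\E_p\,\pi_{e,\epsilon}\le c_e+\eta a_e.
\]
Since no price has increased, $\hat D$ is feasible for $H$, and $s_{e_i}(\hat D)\ge a_{e_i}/4$ for $i\notin I$. Let $D$ be the rounded dual that Lemma~\ref{lem:round} gives for $\hat D$. Its value is at least $c(M)-\Delta/4-1/50\ge c(M)-5\Delta/16$, so it satisfies (1) and (2).
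\end{proof}

\end{document}
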